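# Exotic tilting sheaves and parity sheaves over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mautner and Riche identified Iwahori-constructible parity sheaves on the affine Grassmannian with tilting exotic sheaves on the dual Springer resolution, for certain groups over fields of good characteristic. We remove the hypotheses on the group and on the characteristic. The equivalence holds for every reductive group and every Noetherian coefficient ring of finite global dimension, in particular over $\mathbb Z$ and in bad characteristic. In the same generality we prove its loop-rotation equivariant quantization.

## 1. Introduction

### 1.1. Notation

Let $G\supset B\supset T$ be a split connected reductive group over $\mathbb Z$, a Borel subgroup and a split maximal torus. Let $U$ be the unipotent radical of $B$, and write $\mathfrak g=\mathfrak n\oplus\mathfrak t\oplus\mathfrak n^+$ with $\mathfrak b=\mathfrak n\oplus\mathfrak t$. The roots of $B$ are negative. Let $X=X^*(T)$, and let $\rho,\rho^\vee$ be the half-sums of the positive roots and coroots. Put
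$$\widetilde{\mathcal N}=G\times^B(\mathfrak g/\mathfrak b)^*,\qquad \widetilde{\mathfrak g}=G\times^B(\mathfrak g/\mathfrak n)^*,$$
with $\mathbb G_m$ acting on the fibres with weight $-2$.

Let $\check G\supset\check B\supset\check T$ be the complex dual groups, $\mathrm{Gr}$ the affine Grassmannian of $\check G$, and $I$ the Iwahori subgroup defined by $\check B$. For $\lambda\in X$ let $x_\lambda=z^{-\lambda}\in\mathrm{Gr}$. Let $i_\lambda:\mathrm{Gr}_\lambda\hookrightarrow\mathrm{Gr}$ be its $I$-orbit, of dimension $d_\lambda$. (This orbit is $\mathrm{Gr}_{-\lambda}$ in [MR2].)

### 1.2. Previous results

Mautner and Riche [MR2, Theorems 1.1, 1.2, 1.4] constructed equivalences
$$\mathrm{Parity}_{(I)}(\mathrm{Gr},k)\cong\{\text{tilting exotic sheaves on }\widetilde{\mathcal N}_k\},\tag{1.1}$$
$$K^b\mathrm{Parity}_{(I)}(\mathrm{Gr},k)\cong D^b\mathrm{Coh}^{G\times\mathbb G_m}(\widetilde{\mathcal N}_k),\tag{1.2}$$
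$$K^b\mathrm{Parity}_{I}(\mathrm{Gr},k)\cong D^b\mathrm{Coh}^{G\times\mathbb G_m}(\widetilde{\mathfrak g}_k).\tag{1.3}$$
They assume that $k$ is an algebraically closed field, and that $G$ is a product of general linear groups and of simply connected quasi-simple groups for which $\operatorname{char}k$ is very good. Their comparison of Bott–Samelson objects takes place over $\mathbb Z$ with the excluded primes inverted. In characteristic $0$, (1.2) is due to Arkhipov–Bezrukavnikov–Ginzburg [ABG].

Achar and Rider [AR] proved (1.1) and (1.2) independently. Together with [MR2], their result covers good characteristic when $G$ has simply connected derived group and $\mathfrak g_k$ has a nondegenerate invariant form. It also covers quotients of such groups by separable central isogenies.

A quantized version in characteristic $0$ goes back to Dodd [D]. The related results of Riche [R], Bezrukavnikov–Riche [BR2] and Losev [L] also exclude bad primes. In particular, [L] describes the principal block of modular category $\mathcal O$ through the affine Hecke category for $p$ larger than the Coxeter number.

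These proofs of (1.1) use good characteristic essentially. The proof in [MR2] needs the Kostant slice and the smoothness of the regular centralizer. The proof in [AR] needs the Mirković–Vilonen conjecture, which has counterexamples in bad characteristic [J].

### 1.3. The theorem

Let $t\in\mathbb C^\times$ act on $\mathrm{Gr}$ by the twisted loop rotation $g(z)\mapsto\mathrm{Ad}(\rho(t)^{-1})\,g(t^{-1}z)$. Here $\rho$ is viewed as a cocharacter of the adjoint group of $\check G$. Put
$$\mathbb T=\check T\times\mathbb C^\times,\qquad R=H^\bullet_{\mathbb T}(\mathrm{pt},\mathbb Z)=\mathrm{Sym}(\mathfrak t)[\hbar].$$

Let $A\subset\mathbb T$ be a subtorus and $k$ a commutative Noetherian ring of finite global dimension. Write $\mathrm{Par}_A(k)$ for the category of $A$-equivariant parity complexes on $\mathrm{Gr}$, constructible along $I$-orbits. As in [MR2, §2.1], stalks and costalks are required to be projective over $k$. For $A=1$ this category is $\mathrm{Parity}_{(I)}(\mathrm{Gr},k)$. For $A=\check T$ it is equivalent to $\mathrm{Parity}_I(\mathrm{Gr},k)$.

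A *base ring* is a commutative Noetherian $R$-algebra $S$ of finite global dimension, graded or ungraded. For ungraded $S$, gradings are omitted from all definitions. Let $\mathcal U_S$ be the $S$-algebra generated by $\mathfrak g$, placed in degree $2$, with relations $yy'-y'y=\hbar[y,y']$. Let $\chi$ be the composite $\mathfrak b\to\mathfrak t\to S$.

Define $\mathcal O_S$ as the category of finitely generated graded $B$-equivariant $\mathcal U_S$-modules on which
$$y\cdot m=\chi(y)m+\hbar\,\partial_ym\qquad(y\in\mathfrak b),$$
where $\partial$ is the differential of the $B$-action. The main examples are these.

| $S$ | $\mathcal O_S$ |
|---|---|
| $k$, with $\mathfrak t,\hbar\mapsto0$ | $\mathrm{Coh}^{G\times\mathbb G_m}(\widetilde{\mathcal N}_k)$ |
| $k\otimes\mathrm{Sym}(\mathfrak t)$, with $\hbar\mapsto0$ | $\mathrm{Coh}^{G\times\mathbb G_m}(\widetilde{\mathfrak g}_k)$ |
| $k\otimes R$ | the quantization of the previous category |
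| $k$ ungraded, with $\mathfrak t\mapsto0$, $\hbar\mapsto1$ | finitely generated $(\mathfrak g_k,B_k)$-modules |

Put $\mathcal D_S=D^b\mathcal O_S$. The shift $\langle1\rangle$ raises degrees by one. We write $\mathrm{Hom}^\bullet(C,C')=\bigoplus_n\mathrm{Hom}(C,C'\langle-n\rangle)$ and $\mathrm{RHom}$ for its derived version. Duals over $S$ are denoted by $\vee$. Free and projective $S$-modules are always finitely generated.

In §2 we define standard and costandard objects $\Delta^\lambda,\nabla^\lambda\in\mathcal D_S$, by the recipe that defines the exotic t-structure. An object $P$ is *tilting* if all $\mathrm{RHom}(\Delta^\lambda,P)$ and $\mathrm{RHom}(P,\nabla^\lambda)$ are projective $S$-modules in cohomological degree $0$. These objects form the category $\mathrm{Tilt}_S$. On $\widetilde{\mathcal N}$ over an algebraically closed field they are the tilting exotic sheaves.

**Theorem 1.** *Let $G$, $k$ and $A$ be arbitrary as above, and let $S=H^\bullet_A(\mathrm{pt},k)$. There is an $S$-linear equivalence*
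$$\Theta:\mathrm{Par}_A(k)\xrightarrow{\ \sim\ }\mathrm{Tilt}_S$$
*with the following properties.*

1. *$\Theta\circ[1]\cong\langle-1\rangle\circ\Theta$.*
2. *There are natural isomorphisms of graded $S$-modules*
$$\mathrm{Hom}^\bullet(\Theta E,\nabla^\lambda)^\vee\cong H_A^{\bullet-d_\lambda}(\mathrm{Gr}_\lambda,i_\lambda^*E),\qquad \mathrm{Hom}^\bullet(\Delta^\lambda,\Theta E)\cong H_A^{\bullet-d_\lambda}(\mathrm{Gr}_\lambda,i_\lambda^!E).$$
3. *$\Theta$ commutes with extension of scalars in $k$ and with restriction to subtori of $A$.*
4. *$\Theta$ extends to a triangulated equivalence $K^b\mathrm{Par}_A(k)\cong\mathcal D_S$. This sends the mixed standard and costandard objects to the $\Delta^\lambda$ and $\nabla^\lambda$.*

**Corollary 2.** *The equivalences (1.1)–(1.3) hold for every $G$ and $k$. If $k$ is an algebraically closed field of any characteristic, then (1.1) sends the indecomposable parity sheaf of $\mathrm{Gr}_\lambda$ to the indecomposable tilting object $\mathcal T^\lambda$, and*
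$$(\Theta E:\Delta^\lambda\langle m\rangle)=\dim H^{m-d_\lambda}(i_\lambda^*E),\qquad(\Theta E:\nabla^\lambda\langle m\rangle)=\dim H^{m-d_\lambda}(i_\lambda^!E).$$

**Corollary 3.** *Let $k$ be any field. Let $\mathcal P$ be the idempotent completion of the category with the objects of $\mathrm{Par}_{\mathbb C^\times}(k)$ and morphism spaces $\mathrm{Hom}^\bullet(E,F)/(\hbar-1)$. Then $K^b\mathcal P$ is equivalent to the bounded derived category of finitely generated $(\mathfrak g_k,B_k)$-modules.*

To my knowledge the following are new:

- all cases of bad characteristic, and coefficients in $\mathbb Z$ with no prime inverted;
- the absence of conditions on the root datum;
- the quantized equivalence with modular or integral coefficients;
- the treatment of all blocks of modular category $\mathcal O$ for all primes.

### 1.4. Method

We identify both sides, over $\mathbb Z$ and with loop rotation, with one category of lattices on a moment graph. In that setting the edge labels at a vertex are distinct primes of $R$, even though they may become proportional modulo $p$. The lattices are determined in codimension one, where the primes $(p)$ contribute nothing. No Kostant slice or centralizer is needed.

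The moment graph technique comes from Braden–MacPherson [BM], Fiebig [F] and Fiebig–Williamson [FW], and the reduction to codimension one goes back to [AJS]. The Whittaker functor is modelled on [BF], [D] and [MR2]. Lemma 3.2(c) adapts an argument from [BBM]. The main external input is the characteristic-free study of the exotic t-structure in [MR1], recalled in §3.

## 2. The algebraic category

### 2.1. Verma modules

Let $\mathcal U_S^+\subset\mathcal U_S$ be the $S$-subalgebra generated by $\mathfrak n^+$. Given a $B$-module $F$ over $S$, let $y\in\mathfrak b$ act by $\chi(y)+\hbar\partial_y$ and induce from $\mathfrak b$ to $\mathfrak g$. By the PBW theorem the result is $\operatorname{ind}F=\mathcal U_S^+\otimes_SF$. Thus $\operatorname{ind}$ is an exact left adjoint of the forgetful functor.

Put $V(\lambda)=\operatorname{ind}(S_\lambda)$, where $S_\lambda$ is $S$ with $B$ acting through $\lambda$. On $\widetilde{\mathcal N}$ and $\widetilde{\mathfrak g}$ this is the line bundle $\mathscr O(\lambda)$. Let $\mathcal V_S\subset\mathcal O_S$ consist of the modules that are projective over $\mathcal U_S^+$. Base change in $S$ is exact on $\mathcal V_S$.

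**Lemma 2.1.**

(a) *We have $\mathcal D_S=D^b\mathcal V_S$, and this category is generated by the objects $F\otimes_SV(\lambda)$ with $F$ projective.*

(b) *All $\mathrm{RHom}$ complexes in $\mathcal D_S$ are perfect over $S$ and commute with base change. The complex*
$$\mathrm{RHom}(V(\lambda),V(\mu))=R\Gamma(B,V(\mu)\otimes(-\lambda))$$
*is $S$ if $\lambda=\mu$, and vanishes unless $\lambda-\mu$ is a sum of positive roots.*

*Proof.* (a) The algebra $\mathcal U_S^+$ is Noetherian of finite global dimension, since its PBW associated graded algebra is a polynomial ring over $S$. Every object of $\mathcal O_S$ is a quotient of some $\operatorname{ind}(S\otimes F)$, with $F$ a $B$-module free of finite rank over $\mathbb Z$. Hence every object has a finite resolution by objects of $\mathcal V_S$.

Let $\lambda$ be a minimal weight of $N\in\mathcal V_S$. Then $N_\lambda$ is $S$-projective and $U$-invariant, and $N_\lambda\otimes_SV(\lambda)\to N$ is a split injection of $\mathcal U_S^+$-modules. Induction on the number of weights of $N/\mathfrak n^+N$ proves generation.

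(b) The formula follows by adjunction. Its right side is computed by the weight $\lambda$ part of the normalized Hochschild complex $V(\mu)\otimes\mathbb Z[U]_+^{\otimes\bullet}$. The weights of the augmentation ideal $\mathbb Z[U]_+$ are nonzero sums of positive roots. So this is a bounded complex of free $S$-modules, compatible with base change and with the stated properties. The general case follows from (a). ∎

### 2.2. Standard and costandard objects

Fix a total order $\le$ on $X$ in which each weight has finitely many predecessors, and which on each coset of the root lattice is chosen as in [MR1, §2.5]. In particular it refines the closure order of the $\mathrm{Gr}_\lambda$.

Let $\mathcal D_{<\lambda}$ be the thick subcategory generated by the shifts of the $V(\mu)$ with $\mu<\lambda$, and define $\mathcal D_{\le\lambda}$ likewise. By Lemma 2.1 these subcategories are generated by finite exceptional sequences over $S$, so they are admissible. The projections to their orthogonals are iterated cones of evaluation or coevaluation maps, and they commute with base change.

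Let $\delta_\lambda$ be the least length of a Weyl group element that makes $\lambda$ dominant. Define $\Delta^\lambda$ and $\nabla^\lambda$ as the projections of $V(\lambda)\langle-\delta_\lambda\rangle$ to ${}^\perp\mathcal D_{<\lambda}$ and $\mathcal D_{<\lambda}^\perp$, respectively. There is a canonical map $\Delta^\lambda\to\nabla^\lambda$, whose cone lies in $\mathcal D_{<\lambda}$.

### 2.3. The Whittaker functor

Let $\psi:\mathcal U_S^+\to S$ send the simple Chevalley root vectors to $1$ and the other root vectors to $0$. For $N\in\mathcal V_S$ put
$$\kappa(N)=S_\psi\otimes_{\mathcal U_S^+}N.$$
We give the class of an element of degree $n$ and weight $\nu$ the degree $n-\langle\nu,2\rho^\vee\rangle$. This functor is exact on $\mathcal V_S$. It therefore defines a functor from $\mathcal D_S$ to perfect complexes over $S$, which commutes with base change.

## 3. The closed fibres

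**Until §8 we assume that the derived group of $G$ is simply connected.** Every coroot is then a primitive vector of the lattice $\mathfrak t$.

The letter $\mathbb F$ denotes any of the fields $\overline{\mathbb F}_p$, viewed as a graded base ring by $\mathfrak t,\hbar\mapsto0$.

**Lemma 3.1.** *Let $K$ be a perfect complex of graded $R$-modules. Suppose that every $\mathbb F\otimes^L_RK$ has cohomology only in degrees $[a,b]$. Then $K$ is isomorphic to a complex of graded free modules in degrees $[a,b]$.*

*Proof.* The set of primes where the fibre of $K$ has cohomology outside $[a,b]$ is closed and $\mathbb G_m$-stable. If it were nonempty, it would contain some ideal $(p,\mathfrak t,\hbar)$. So $K$ has Tor-amplitude in $[a,b]$. Finally, graded projective $R$-modules are free. ∎

Over $\mathbb F$, our $\Delta^\lambda$ and $\nabla^\lambda$ are the normalized exotic standard and costandard objects. We use the following results of [MR1], which are stated there for every characteristic; see also [MR2, §5.2]. Two small cases of the braid relations are discussed in the appendix.

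**(E1)** [MR1, §2.5, Corollary 3.10, §3.5]. The complex $\mathrm{RHom}(\Delta^\lambda,\nabla^\mu)$ is $\mathbb F$ if $\lambda=\mu$ and $0$ otherwise. There is a bounded t-structure for which $D^{\le0}$ is generated under extensions by the $\Delta^\lambda\langle n\rangle[m]$ with $m\ge0$, and $D^{\ge0}$ by the $\nabla^\lambda\langle n\rangle[m]$ with $m\le0$. Its heart is a graded highest weight category with standard objects $\Delta^\lambda$ and costandard objects $\nabla^\lambda$. In particular $\mathscr O=\Delta^0=\nabla^0$ is simple.

**(E2)** [MR1, §3.3, Proposition 3.7]. The extended affine braid group acts on the right on $\mathcal D_{\mathbb F}$ by functors $J_b$. It is generated by the $T_s$ for finite simple reflections $s$ and by the Bernstein elements $\theta_\lambda$, and $J_{\theta_\lambda}=\mathscr O(\lambda)\otimes-$. Let $w_\lambda$ be the shortest element of $Wt_\lambda$; it has length $d_\lambda$. Then
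$$\nabla^\lambda\cong J_{T_{w_\lambda}}\mathscr O,\qquad\Delta^\lambda\cong J_{T_{w_\lambda^{-1}}}^{-1}\mathscr O.$$
For every $w$ in the extended affine Weyl group, $\nabla_w:=J_{T_w}\mathscr O$ is a grading shift of a costandard object.

**(E3)** [MR1, (3.1), (3.2)]. For a finite simple reflection $s$ there are functorial distinguished triangles
$$\Psi_s\to J_{T_s}\to\langle-1\rangle,\qquad\langle1\rangle\to J_{T_s}^{-1}\to\Psi_s.$$
The values of $\Psi_s$ are supported on $G\times^B(\mathfrak g/\mathfrak p_s)^*$, where $\mathfrak p_s$ is the minimal parabolic subalgebra of $s$.

For an affine simple reflection $s$, the element $T_s$ is conjugate to some $T_{s'}$ with $s'$ finite [MR2, §2.5]. So triangles of the same form exist for all simple reflections.

**Lemma 3.2.** *Over $\mathbb F$ the following hold.*

(a) *Each $J_{T_w}^{-1}$ is left t-exact.*

(b) *We have $\kappa\nabla^\lambda\cong\mathbb F\langle-d_\lambda\rangle$ and $\kappa\Delta^\lambda\cong\mathbb F\langle d_\lambda\rangle$. The functor $\kappa$ is t-exact.*

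(c) *If $C$ has a costandard filtration and $C'$ is in the heart, then $\kappa$ is injective on $\mathrm{Hom}^\bullet(C,C')$.*

*Proof.* (a) Elements of length zero permute the $\nabla_w$. So it suffices to show that $J_{T_s}^{-1}\nabla_w\in D^{\ge0}$ for simple $s$. If $ws<w$, this object is $\nabla_{ws}$. If $ws>w$, then $J_{T_s}\nabla_w=\nabla_{ws}$, so the first triangle gives $\Psi_s\nabla_w\in D^{\ge0}$. The second triangle then gives the claim.

(b) Here $\kappa$ is the derived fibre at the point $[1:\psi]\in\widetilde{\mathcal N}$. This point lies on none of the divisors in (E3). Thus $\kappa J_{T_s}\cong\kappa\langle-1\rangle$ for finite $s$. Also $\kappa J_{\theta_\lambda}\cong\kappa\langle-\langle\lambda,2\rho^\vee\rangle\rangle$. The length homomorphism $\ell$ of the braid group sends $T_s$ to $1$ and $\theta_\lambda$ to $\langle\lambda,2\rho^\vee\rangle$. Hence
$$\kappa J_b\cong\kappa\langle-\ell(b)\rangle\quad\text{for all }b.\tag{3.1}$$
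Now apply (E2) and (E1).

(c) By exactness, it suffices to show that $\kappa$ kills no nonzero quotient $L$ of $C$. Passing to a subquotient and shifting, we may assume that $L$ is a quotient of $\nabla^\lambda=J\mathscr O$, where $J=J_{T_{w_\lambda}}$. We obtain a nonzero map $\mathscr O\to J^{-1}L$, and $J^{-1}L\in D^{\ge0}$ by (a). Since $\mathscr O$ is simple, it embeds in the zeroth exotic cohomology of $J^{-1}L$. So $\kappa J^{-1}L\ne0$, and $\kappa L\neq0$ by (3.1). ∎

Lemma 3.1 and base change now give, over every base ring,
$$\mathrm{RHom}(\Delta^\lambda,\nabla^\mu)=\begin{cases}S&\lambda=\mu,\\0&\lambda\ne\mu,\end{cases}\qquad\kappa\nabla^\lambda\cong S\langle-d_\lambda\rangle,\qquad\kappa\Delta^\lambda\cong S\langle d_\lambda\rangle.\tag{3.2}$$
The canonical map identifies $\mathrm{RHom}(\Delta^\lambda,\nabla^\lambda)$ with the derived endomorphisms of either object. So it is a generator, and both objects are exceptional.

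## 4. Tilting objects

Let $C\mapsto C^{\ge\lambda}$ and $C\mapsto C^{>\lambda}$ be the projections to $\mathcal D_{<\lambda}^\perp$ and $\mathcal D_{\le\lambda}^\perp$. By (3.2) there are triangles
$$\mathrm{RHom}(\Delta^\lambda,C)\otimes\nabla^\lambda\to C^{\ge\lambda}\to C^{>\lambda}.\tag{4.1}$$
Dually, $C$ is an iterated extension of the objects $\mathrm{RHom}(C,\nabla^\lambda)^\vee\otimes\Delta^\lambda$, with the larger weights occurring as subobjects. Consequently $\mathrm{RHom}(P,P')$ is a projective module in degree $0$ when $P$ and $P'$ are tilting.

Composition gives an isomorphism
$$\mathrm{RHom}(\Delta^\lambda,C)\cong\mathrm{RHom}(C,\nabla^\lambda)^\vee\qquad(C\in\mathcal D_{\le\lambda}),\tag{4.2}$$
as one checks on the generators $\nabla^\mu$, $\mu\le\lambda$.

The next lemma is Ringel's construction by universal extensions.

**Lemma 4.1.** *For each $\lambda$ there is $P_\lambda\in\mathrm{Tilt}_R$ with $P_\lambda^{\ge\lambda}\cong\nabla^\lambda$.*

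*Proof.* By descending induction on $\mu\le\lambda$ we construct $C_\mu$ with two properties:

- it is an iterated extension of one copy of $\Delta^\lambda$ and of grading shifts of the $\Delta^\nu$ with $\mu\le\nu<\lambda$;
- $\mathrm{RHom}(\Delta^\nu,C_\mu)$ is free in degree $0$ for all $\nu\ge\mu$.

Start with $C_\lambda=\Delta^\lambda$. Let $C$ be the object built for the successor of $\mu$, and put $K=\mathrm{RHom}(\Delta^\mu,C)$. Over each $\mathbb F$ the object $C$ lies in the heart, so $\mathbb F\otimes^LK$ lies in degrees $\ge0$.

Apply (4.2) to the fibre of $C\to C^{>\mu}$. Since $\mathrm{RHom}(C,\nabla^\mu)=0$, we get
$$K\cong\mathrm{RHom}(C^{>\mu},\nabla^\mu)^\vee[-1].$$
By (4.1) and induction, $C^{>\mu}$ is an iterated extension of grading shifts of costandard objects. So it lies in the heart over each $\mathbb F$, and $\mathbb F\otimes^LK$ lies in degrees $\le1$.

By Lemma 3.1, $K\cong[K^0\to K^1]$ with both terms free. Let $C_\mu$ be the cone of the evaluation map $K^1\otimes\Delta^\mu[-1]\to C$. Then $\mathrm{RHom}(\Delta^\mu,C_\mu)=K^0$, and the complexes for $\nu>\mu$ are unchanged. The last object constructed is $P_\lambda$. ∎

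We shall use the following formal lemma three times.

**Lemma 4.2.** *Let $\mathcal C$ be an additive category with full additive functors $M\mapsto M^{\ge\lambda}$, $\lambda\in X$. Assume that each functor factors through the preceding one, that the first is faithful, and that each object is killed for large $\lambda$. Write $M^{>\lambda}$ for the value of the next functor.*

*Let $\mathcal A$ be a class of objects closed under finite sums. Suppose that every endomorphism of $M^{\ge\lambda}$ inducing zero on $M^{>\lambda}$ factors through $P^{\ge\lambda}$ for some $P\in\mathcal A$. Then every object is a retract of an object of $\mathcal A$.*

*Proof.* By descending induction we find $e\in\mathrm{End}(M)$ factoring through $\mathcal A$, with $e^{\ge\lambda}=1$. For large $\lambda$ take $e=0$. Suppose that $e^{>\lambda}=1$. Factor $(1-e)^{\ge\lambda}$ through some $P^{\ge\lambda}$, lift both maps by fullness, and add their composite to $e$. At the least weight we obtain $e=1$. ∎

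For an additive category $\mathcal C$ with graded $R$-modules of morphisms, let $S\otimes\mathcal C$ denote the idempotent completion of the category with morphisms $S\otimes_R\mathrm{Hom}^\bullet$. If $S$ is graded, we take the degree $0$ part.

**Proposition 4.3.** *For every base ring $S$ we have $S\otimes\mathrm{Tilt}_R\cong\mathrm{Tilt}_S$ and $K^b\mathrm{Tilt}_S\cong\mathcal D_S$.*

*Proof.* The category $\mathrm{Tilt}_S$ is idempotent complete, and the first functor is fully faithful by Lemma 2.1(b). For essential surjectivity, apply Lemma 4.2 to the sums of shifts of the $S\otimes P_\lambda$.

The projections are full on tilting objects. Indeed $\mathrm{Hom}(P^{\ge\lambda},P'^{\ge\lambda})=\mathrm{Hom}(P,P'^{\ge\lambda})$, and the fibre of $P'\to P'^{\ge\lambda}$ is an iterated extension of objects $F\otimes\nabla^\mu$ with $F$ projective. The factorization hypothesis follows from (4.1).

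The tilting objects generate $\mathcal D_S$ and have no Ext groups in nonzero degrees. The second equivalence follows by derived Morita theory [K]. ∎

## 5. Lattices on the moment graph

Join distinct weights $\lambda,\mu$ by an *edge* if $\mu-\lambda\in\mathbb Z\alpha$ for a positive root $\alpha$. Its *label* is
$$a_{\lambda\mu}=\alpha^\vee+\hbar\,\big\langle\tfrac{\lambda+\mu}2-\rho,\alpha^\vee\big\rangle\in R.$$
Labels are prime elements, because coroots are primitive. Distinct edges at one vertex have non-associate labels. So for a prime $\mathfrak p\subset R$ of height at most one, the edges with label in $\mathfrak p$ are disjoint. They partition $X$ into *$\mathfrak p$-blocks* of size one or two.

This is the moment graph of $\mathrm{Gr}$. Indeed, the affine root subgroup $\{u_{\alpha^\vee}(cz^m)\}$ has $\mathbb T$-weight $\alpha^\vee-(m+\langle\rho,\alpha^\vee\rangle)\hbar$. Its reflection exchanges $x_\lambda$ and $x_\mu$ exactly when $\mu-\lambda\in\mathbb Z\alpha$ and $m=-\langle\lambda+\mu,\alpha^\vee\rangle/2$. The usual coordinates on Schubert cells therefore give:

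**(G)** As a $\mathbb T$-variety, $\mathrm{Gr}_\mu$ is a sum of lines of weights $\pm a_{\lambda\mu}$, one for each edge with $\lambda<\mu$. The closure of such a line is a $\mathbb P^1$, obtained by adding $x_\lambda$. In particular there are exactly $d_\mu$ such edges.

Let $Q=\operatorname{Frac}R$. A *lattice* is a finitely generated torsion-free graded $R$-module $M$ with a decomposition $Q\otimes M=\bigoplus_{\lambda\in X}M_Q^\lambda$ into subspaces spanned by homogeneous elements of $M$. Morphisms are graded $R$-linear maps preserving the decompositions.

For $Y\subset X$, let $M^Y$ be the image of $M$ in $\bigoplus_{\lambda\in Y}M_Q^\lambda$; it is again a lattice. This defines $M^\lambda$, $M^{\ge\lambda}$ and $M^{>\lambda}$. Put $M^{[\lambda]}=\ker(M^{\ge\lambda}\to M^{>\lambda})$. We write $m_\lambda$ for the components of $m\in M$.

Let $\mathcal B$ be the category of lattices satisfying the following conditions.

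- **(L1)** All $M^\lambda$ and $M^{\ge\lambda}$ are free over $R$.
- **(L2)** For each prime $\mathfrak p$ of height one, $M_{\mathfrak p}=\bigoplus_YM^Y_{\mathfrak p}$, where $Y$ runs over the $\mathfrak p$-blocks.
- **(L3)** For each edge $\lambda<\mu$, with label $a$ and $\mathfrak p=(a)$, we have $M_{\mathfrak p}\cap M_Q^\mu=aM^\mu_{\mathfrak p}$.

**Proposition 5.1.** *Suppose that for each $\lambda$ we are given $L_\lambda\in\mathcal B$ with $L_\lambda^{>\lambda}=0$ and $L_\lambda^\lambda$ of rank one. Then every object of $\mathcal B$ is a retract of a finite sum of shifts of the $L_\lambda$.*

*Proof.* Let $M\in\mathcal B$, and let $\lambda<\mu$ be an edge with label $a$. Put $\mathfrak p=(a)$. If $m\in M$ has $m_\lambda=0$, then (L1)–(L3) give $m_\mu\in aM^\mu_{\mathfrak p}\cap M^\mu=aM^\mu$. So there is a well-defined map
$$r_{\lambda\mu}:M^\lambda\to M^\mu/aM^\mu,\qquad m_\lambda\mapsto m_\mu.$$
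By (L3), $M_{\mathfrak p}^{\{\lambda,\mu\}}$ consists of all pairs $(u,v)\in M_{\mathfrak p}^\lambda\oplus M_{\mathfrak p}^\mu$ with $r_{\lambda\mu}(u)\equiv v$ modulo $a$. We claim that
$$M^{\ge\nu}=\Big\{(m_\lambda)\in\bigoplus_{\lambda\ge\nu}M^\lambda\ :\ r_{\lambda\mu}(m_\lambda)\equiv m_\mu\text{ for all edges }\nu\le\lambda<\mu\Big\}.\tag{5.1}$$
The left side is contained in the right side. By (L2) and the preceding description, they agree at every prime of height one. The left side is free, so it is the intersection of these localizations. This proves (5.1).

Next let $M,N\in\mathcal B$, and let $f:M^{>\lambda}\to N^{>\lambda}$ be a morphism, with components $f_\mu$. We extend it to $M^{\ge\lambda}$. For each element $u$ of a homogeneous basis of $M^\lambda$, choose a homogeneous $m\in M$ with $m_\lambda=u$. Choose a homogeneous $n\in N$ lifting $f((m_\mu)_{\mu>\lambda})$, and set $f_\lambda(u)=n_\lambda$. Then $r_{\lambda\mu}f_\lambda=f_\mu r_{\lambda\mu}$ for all edges $\lambda<\mu$. By (5.1), the pair $(f_\lambda,f)$ maps $M^{\ge\lambda}$ to $N^{\ge\lambda}$.

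Iterating, we see that the functors $M\mapsto M^{\ge\lambda}$ are full on $\mathcal B$. An endomorphism of $M^{\ge\lambda}$ inducing zero on $M^{>\lambda}$ factors through $M^\lambda$, which is a sum of shifts of $L_\lambda^{\ge\lambda}$. Lemma 4.2 finishes the proof. ∎

## 6. Parity complexes

Let $\mathrm{Gr}_{\ge\lambda}$ and $\mathrm{Gr}_{>\lambda}$ be the evident open unions of orbits. We recall standard facts from [JMW, Proposition 2.6, §4.1] and [MR2, Lemma 2.2, §3.6]. For sheaves, $\mathrm{Hom}^\bullet$ is formed using $[1]$.

For $E,F\in\mathrm{Par}_A(k)$, the complexes $i_\lambda^*E$ and $i_\lambda^!E$ are sums of shifted constant sheaves with projective coefficients. There are exact sequences of projective $H_A^\bullet(\mathrm{pt},k)$-modules
$$0\to\mathrm{Hom}^\bullet(i_\lambda^*E,i_\lambda^!F)\to\mathrm{Hom}^\bullet_{\mathrm{Gr}_{\ge\lambda}}(E,F)\to\mathrm{Hom}^\bullet_{\mathrm{Gr}_{>\lambda}}(E,F)\to0,\tag{6.1}$$
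$$0\to H_A^\bullet(i_\lambda^!E)\to H_A^\bullet(\mathrm{Gr}_{\ge\lambda},E)\to H_A^\bullet(\mathrm{Gr}_{>\lambda},E)\to0.\tag{6.2}$$
These modules commute with change of $k$ and of $A$. For a Bott–Samelson resolution $\pi:Z\to\overline{\mathrm{Gr}_\lambda}$, the complex $E_\lambda=\pi_*\underline{\mathbb Z}[d_\lambda]$ lies in $\mathrm{Par}:=\mathrm{Par}_{\mathbb T}(\mathbb Z)$.

By (6.1), Lemma 4.2 applies to the restriction functors. So every object of $\mathrm{Par}_A(k)$ is a retract of a sum of shifts of the $k\otimes E_\lambda$. Since $\mathrm{Par}_A(k)$ is idempotent complete,
$$H_A^\bullet(\mathrm{pt},k)\otimes\mathrm{Par}\cong\mathrm{Par}_A(k).\tag{6.3}$$

For $E\in\mathrm{Par}$ put $M=H^\bullet_{\mathbb T}(\mathrm{Gr},E)$. The localization theorem [GKM, Theorem 6.2] makes $M$ a lattice, with $M_Q^\lambda=Q\otimes H^\bullet_{\mathbb T}(E_{x_\lambda})$.

**Proposition 6.1.** *The functor $E\mapsto M$ is an equivalence $\mathrm{Par}\cong\mathcal B$. Moreover*
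$$M^\lambda=H_{\mathbb T}^\bullet(i_\lambda^*E),\qquad M^{[\lambda]}=H_{\mathbb T}^\bullet(i_\lambda^!E).$$

This is an integral form of results of [FW]. We include a proof.

*Proof.* **Condition (L1).** By (6.2) and localization, $M^{\ge\lambda}=H^\bullet_{\mathbb T}(\mathrm{Gr}_{\ge\lambda},E)$. This module is free, and $M^{[\lambda]}$ is as stated.

To identify $M^\lambda$, we must show that $M\to H^\bullet_{\mathbb T}(E_x)$ is surjective for $x=x_\lambda$. We may assume that $E=\pi_*\underline{\mathbb Z}$ for a Bott–Samelson variety $Z$. A translate of the big cell gives a $\mathbb T$-stable affine neighbourhood of $x$ in $\pi(Z)$, which a conjugate of loop rotation contracts to $x$. So we can choose a cocharacter $\gamma$ of $\mathbb T$ with finitely many fixed points on $Z$, such that no $y\ne x$ in $\pi(Z)$ has $\lim_{t\to0}\gamma(t)y=x$.

Then $\pi^{-1}(x)$ is a union of Białynicki-Birula cells. Its complement is therefore paved by affine spaces, and has no odd equivariant cohomology with compact supports. Hence $H^\bullet_{\mathbb T}(Z)\to H^\bullet_{\mathbb T}(\pi^{-1}(x))$ is surjective.

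**Conditions (L2) and (L3).** Let $\mathfrak p$ have height one. Let $\mathrm{Gr}^{\mathfrak p}$ be the union of the fixed points and of the curves in (G) with label in $\mathfrak p$. Its components are points and projective lines, indexed by the $\mathfrak p$-blocks.

On each cell, the restriction map
$$H^\bullet_{\mathbb T,c}(\mathrm{Gr}_\mu,E)\to H^\bullet_{\mathbb T,c}(\mathrm{Gr}_\mu\cap\mathrm{Gr}^{\mathfrak p},E)$$
is multiplication by an Euler class, which is a product of labels outside $\mathfrak p$. By induction on cells, $M_{\mathfrak p}=H^\bullet_{\mathbb T}(\mathrm{Gr}^{\mathfrak p},E)_{\mathfrak p}$. This gives (L2).

Let $\mathbb P^1=\mathbb A^1\cup\{x_\lambda\}$ be the curve of an edge $\lambda<\mu$. The kernel of $H^\bullet_{\mathbb T}(\mathbb P^1,E)\to H^\bullet_{\mathbb T}(E_{x_\lambda})$ is the image of $H^\bullet_{\mathbb T,c}(\mathbb A^1,E)$. On $\mathbb A^1$ the complex $E$ is a sum of shifted constant sheaves. So the restriction of this kernel to $x_\mu$ is $a_{\lambda\mu}M^\mu$, which gives (L3).

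**Equivalence.** Let $N$ be the lattice of $F\in\mathrm{Par}$. Cohomology maps (6.1) to the left exact sequence
$$0\to\mathrm{Hom}_R^\bullet(M^\lambda,N^{[\lambda]})\to\mathrm{Hom}^\bullet(M^{\ge\lambda},N^{\ge\lambda})\to\mathrm{Hom}^\bullet(M^{>\lambda},N^{>\lambda}).$$
The map on the left terms is an isomorphism, since $i_\lambda^*E$ and $i_\lambda^!F$ are sums of shifted constant sheaves on an affine space. Descending induction gives full faithfulness. Essential surjectivity follows from Proposition 5.1, applied to the lattices of the $E_\lambda$, because $\mathrm{Par}$ is idempotent complete. ∎

## 7. Tilting objects as lattices

### 7.1. Blocks in codimension one

Choose a positive definite $W$-invariant form on $X\otimes\mathbb Q$. Scale it so that the associated Casimir element $\Omega$ lies in $\mathcal U_R$. This element is central and $B$-invariant, so it acts naturally on every object of $\mathcal D_R$.

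Let $\xi\in X\otimes R$ be the tautological element. The Casimir element acts on $V(\lambda)$ by
$$q_\lambda=(\xi+\hbar\lambda,\ \xi+\hbar\lambda-2\hbar\rho).$$
Thus
$$q_\mu-q_\lambda=\hbar\, b_{\lambda\mu},\qquad b_{\lambda\mu}=\big(\mu-\lambda,\ 2\xi+\hbar(\lambda+\mu-2\rho)\big).\tag{7.1}$$
If $\mu-\lambda=n\alpha$ with $\alpha$ a positive root, then
$$b_{\lambda\mu}=n(\alpha,\alpha)\,a_{\lambda\mu}.\tag{7.2}$$

**Lemma 7.1.** *Let $\mathfrak p$ have height at most one, and let $\lambda,\mu$ lie in different $\mathfrak p$-blocks. Then $\mathrm{RHom}(V(\lambda),V(\mu))_{\mathfrak p}=0$.*

*Proof.* We may assume that $\mu-\lambda$ is in the root lattice. Let $\Sigma\subset\operatorname{Spec}R$ be the support of $\mathrm{RHom}(V(\lambda),V(\mu))$. It is closed.

We first show that *every $\mathfrak q\in\Sigma$ containing $\hbar$ contains a coroot*. Suppose that $\mathfrak q$ contains $\hbar$ but no coroot. Let $K$ be its residue field. Let $\bar\xi\in\mathfrak t_K^*$ be the image of $\xi$, extended by zero on the root spaces. As a $B$-module,
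$$V(\mu)_K=K[\bar\xi+\mathfrak b^\perp]\otimes\mu.$$
The orbit map $U_K\to\bar\xi+\mathfrak b^\perp$ is $T$-equivariant. Its differential at $1$ is diagonal, with the nonzero entries $\pm\bar\xi(\alpha^\vee)$. Both coordinate rings are polynomial rings, positively graded by $2\rho^\vee$, so the orbit map is an isomorphism. Thus $\bar\xi+\mathfrak b^\perp\cong B_K/T_K$, and
$$R\Gamma(B,V(\mu)_K\otimes(-\lambda))=R\Gamma(T,K_{\mu-\lambda})=0.$$
Hence $\mathfrak q\notin\Sigma$, as required.

Since coroots are primitive, no ideal $(p,\hbar)$ with $p$ a prime number lies in $\Sigma$. Therefore none of $(0)$, $(p)$ and $(\hbar)$ lies in $\Sigma$.

Suppose that $\mathfrak p\in\Sigma$. Naturality of $\Omega$ gives $q_\mu-q_\lambda\in\mathfrak p$. So $\mathfrak p$ is generated by the primitive linear form proportional to $b_{\lambda\mu}$. Let $b'\in\mathfrak t$ be a primitive vector proportional to $(\mu-\lambda,\xi)$. The prime $(\hbar,b')$ contains $\mathfrak p$, so it lies in $\Sigma$ and contains a coroot $\alpha^\vee$.

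It follows that $\mu-\lambda$ is proportional to $\alpha$. Being in the root lattice, it lies in $\mathbb Z\alpha$. By (7.2), $\mathfrak p=(a_{\lambda\mu})$. Then $\lambda$ and $\mu$ lie in the same block, a contradiction. ∎

Thus $\mathcal D_{R_{\mathfrak p}}$ is the direct sum of subcategories indexed by the $\mathfrak p$-blocks, each generated by its Verma modules. The projections of §2.2 respect this decomposition. So $\Delta^\mu_{\mathfrak p}$ and $\nabla^\mu_{\mathfrak p}$ lie in the summand of the block of $\mu$. If $\mu$ is the least element of its block, the canonical map $\Delta^\mu_{\mathfrak p}\to\nabla^\mu_{\mathfrak p}$ is an isomorphism.

In particular, over $Q$ the Verma modules are mutually orthogonal and $\Delta^\lambda_Q=V(\lambda)_Q=\nabla^\lambda_Q$.

### 7.2. The equivalence

Let $P\in\mathrm{Tilt}_R$. By (3.2) and (4.1), $M=\kappa P$ is a graded free module in cohomological degree $0$. The decomposition
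$$P_Q=\bigoplus_\lambda\mathrm{Hom}^\bullet(\Delta^\lambda,P)\otimes_R\Delta^\lambda_Q$$
makes $M$ a lattice.

**Proposition 7.2.** *The functor $\kappa$ is an equivalence $\mathrm{Tilt}_R\cong\mathcal B$. There are natural isomorphisms*
$$M^\lambda\cong\mathrm{Hom}^\bullet(P,\nabla^\lambda)^\vee\langle-d_\lambda\rangle,\qquad M^{[\lambda]}\cong\mathrm{Hom}^\bullet(\Delta^\lambda,P)\langle-d_\lambda\rangle.$$

*Proof.* **Full faithfulness.** Let $C$ be tilting or costandard. The map
$$\mathrm{Hom}^\bullet(P,C)\to\mathrm{Hom}_R^\bullet(\kappa P,\kappa C)\tag{7.3}$$
is a map of graded free modules. It is injective over every $\mathbb F$ by Lemma 3.2(c). Lemma 3.1, applied to its cone, shows that it is split injective.

Take $C$ tilting. Over $Q$, the image of (7.3) consists of all maps preserving the decompositions. Since the cokernel of (7.3) is torsion-free, the same holds over $R$. So $\kappa$ is fully faithful as a functor to lattices.

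**Condition (L1).** Take $C=\nabla^\lambda$ in (7.3) and dualize. We obtain a surjection
$$M\to\mathrm{Hom}^\bullet(P,\nabla^\lambda)^\vee\otimes\kappa\nabla^\lambda$$
onto a free module. Over $Q$ it is the projection to $M_Q^\lambda$, so its target is $M^\lambda$.

Similarly, $\kappa$ turns the triangles (4.1) for $P$ into short exact sequences of free modules. Hence $M^{\ge\lambda}=\kappa(P^{\ge\lambda})$ is free, and $M^{[\lambda]}=\mathrm{Hom}^\bullet(\Delta^\lambda,P)\otimes\kappa\nabla^\lambda$. With (3.2), this proves (L1) and both formulas.

**Condition (L2).** Apply $\kappa$ to the block decomposition $P_{\mathfrak p}=\bigoplus_YP^Y$.

**Condition (L3).** By (3.2), $\kappa$ sends the canonical map $\Delta^\mu\to\nabla^\mu$ to multiplication by an element $c_\mu\in R$ of degree $2d_\mu$. This element is nonzero, since the map is invertible over $Q$. It is a unit at every height one prime other than the $(a_{\lambda\mu})$ with $\lambda<\mu$, because at such a prime $\mu$ is least in its block.

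Let $Y=\{\lambda<\mu\}$ be an edge, with label $a$ and $\mathfrak p=(a)$. Put $F_\nu=\mathrm{Hom}^\bullet(P,\nabla^\nu)_{\mathfrak p}^\vee$. The standard filtration of $P^Y$ is a triangle
$$F_\mu\otimes\Delta^\mu\to P^Y\to F_\lambda\otimes\Delta^\lambda.$$
So $M_{\mathfrak p}\cap M_Q^\mu=F_\mu\otimes\kappa\Delta^\mu$. This maps to $M^\mu_{\mathfrak p}=F_\mu\otimes\kappa\nabla^\mu$ through the canonical map. Therefore
$$M_{\mathfrak p}\cap M_Q^\mu=c_\mu M_{\mathfrak p}^\mu.\tag{7.4}$$

The operator $\Omega-q_\lambda$ preserves $M^Y_{\mathfrak p}$, and maps it onto $(q_\mu-q_\lambda)M^\mu_{\mathfrak p}$. By (7.1) and (7.2) this submodule is $aM^\mu_{\mathfrak p}$, since $\hbar$ and the nonzero integers are units in $R_{\mathfrak p}$. Take $P=P_\mu$, for which $M^\mu\neq0$. Then (7.4) shows that $c_\mu$ divides $a$ in $R_{\mathfrak p}$.

We have now bounded the valuation of $c_\mu$ at every prime of height one. It follows that $c_\mu$ divides the product of the labels $a_{\lambda\mu}$ over all edges with $\lambda<\mu$. By (G), this product also has degree $2d_\mu$. Hence
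$$c_\mu=\pm\prod_{\text{edges }\lambda<\mu}a_{\lambda\mu},$$
and (7.4) becomes (L3) for every $P$.

**Essential surjectivity.** Apply Proposition 5.1 to the lattices $\kappa P_\lambda$, and use that $\mathrm{Tilt}_R$ is idempotent complete. ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* Suppose first that the derived group of $G$ is simply connected. Propositions 6.1 and 7.2 give $R$-linear equivalences
$$\mathrm{Par}\cong\mathcal B\cong\mathrm{Tilt}_R.$$
They match $[1]$ with $\langle-1\rangle$. Comparing the formulas for $M^\lambda$ and $M^{[\lambda]}$ gives (2) in this case.

Apply $S\otimes-$. By (6.3) and Proposition 4.3 we obtain $\Theta$ for all $A$ and $k$, with properties (1) and (3). The modules in (2) commute with base change and with direct summands, so (2) holds in general.

Proposition 4.3 gives the equivalence in (4). By (2), it matches the subcategory generated by parity complexes supported on $\bigcup_{\mu<\lambda}\mathrm{Gr}_\mu$ with $\mathcal D_{<\lambda}$. The mixed standard and costandard objects are the projections of $k\otimes E_\lambda$ to the two orthogonals of this subcategory. By (2) again, their images are $\Delta^\lambda$ and $\nabla^\lambda$.

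For general $G$, choose a central extension $G'\to G$ by a split torus $Z$ such that $G'$ has simply connected derived group. For example, pull back the extension $(G_{\rm sc}\times T_{\rm sc})/Z(G_{\rm sc})$ of $G_{\rm ad}$. Then $X\subset X'$ is a union of cosets of the root lattice, $\mathbb T\subset\mathbb T'$, and every base ring for $G$ is one for $G'$.

The reduced space $\mathrm{Gr}$ is the union of the components of $\mathrm{Gr}'$ indexed by these cosets, with the same strata. Likewise $\mathcal O_S$ is the direct factor of $\mathcal O'_S$ consisting of modules with weights in $X$. Indeed, $Z$ acts trivially on such a module, and $\operatorname{Lie}Z$ then acts by $\chi+\hbar\partial=0$.

Standard, costandard and tilting objects respect the decomposition into cosets. By (2), the equivalence for $(G',A,k)$ restricts to the required equivalence for $(G,A,k)$. Proposition 4.3 passes to $G$ in the same way. ∎

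*Proof of Corollary 2.* Take $A=1$ and $A=\check T$. Over a field, the multiplicity formulas are the graded dimensions in Theorem 1(2). The indecomposable parity sheaf of $\mathrm{Gr}_\lambda$ goes to an indecomposable tilting object. Its standard factors are one copy of $\Delta^\lambda$ and shifts of $\Delta^\mu$ with $\mu<\lambda$. This characterizes $\mathcal T^\lambda$. ∎

*Proof of Corollary 3.* Theorem 1 for $A=\mathbb C^\times$ identifies $\mathrm{Par}_{\mathbb C^\times}(k)$ with $\mathrm{Tilt}_{k[\hbar]}$. Apply Proposition 4.3 to the ungraded base ring $k[\hbar]/(\hbar-1)$. ∎

## Appendix. The braid relations in two small characteristics

The paper [MR1] is stated for all characteristics. However, the construction of the braid group action that it quotes from [BR1] excludes type $F_4$ in characteristic $2$ and type $G_2$ in characteristic $3$. The following argument covers these cases as well.

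Consider first the statements involving a single finite simple reflection $s$. These are the invertibility of the Fourier–Mukai kernel of $J_{T_s}$, the triangles (E3), the Bernstein relations, and the effect of $J_{T_s}^{\pm1}$ on line bundles. They are pulled back from the Levi subgroup $L_s$ along the flat morphism of stacks
$$(\mathfrak g/\mathfrak u_s)^*/P_s\to\mathfrak l_s^*/L_s,$$
where $P_s$ is the minimal parabolic and $\mathfrak u_s$ is the Lie algebra of its unipotent radical. The derived group of $L_s$ is $\mathrm{SL}_2$, so no characteristic is excluded. It remains to prove the finite braid relations.

Let $\Pi$ be the projection to the right orthogonal of the shifts of the $\mathscr O(\mu)$, for $\mu$ in the convex hull of $W\lambda$ but not in $W\lambda$. The rank-one statements give
$$J_{T_s}^{-1}\Pi\mathscr O(\lambda)\cong\Pi\mathscr O(s\lambda)\langle-1\rangle$$
whenever $s\lambda$ is strictly below $\lambda$ in the dominance order [MR1, Lemma 3.2]. For dominant $\lambda$ we have $\Pi\mathscr O(\lambda)=\mathscr O(\lambda)$, by Lemma 2.1(b). So for strictly dominant $\lambda$, the two sides of a braid relation in the functors $J_{T_s}^{-1}$ take isomorphic values on $\mathscr O(\lambda)$.

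Let $\beta$ be the composite of one side with the inverse of the other. It fixes all these line bundles. It has a $G\times\mathbb G_m$-equivariant kernel $K$, supported on $\widetilde{\mathcal N}\times_{\mathfrak g^*}\widetilde{\mathcal N}$.

For a closed point $y$, let $K_y$ be the derived restriction of $K$ to $\widetilde{\mathcal N}\times\{y\}$. Its support is projective, and $\mathscr O(\lambda)$ is ample on it. By base change, $R\Gamma(K_y\otimes\mathscr O(n\lambda))\cong\mathbb F$ for all $n\ge1$. Serre's theorems imply that $K_y$ is a sheaf of length one in degree $0$. Hence $K$ is a sheaf, finite and flat of rank one over the second factor. It is therefore a line bundle on the graph of an equivariant morphism $f:\widetilde{\mathcal N}\to\widetilde{\mathcal N}$ over $\mathfrak g^*$.

The composite of $f$ with the projection to $G/B$ is $\mathbb G_m$-invariant. So it factors through a $G$-equivariant endomorphism of $G/B$, which must be the identity. Thus $f=\mathrm{id}$, and $\beta$ is the tensor product with an equivariant line bundle. That bundle is trivial because $\beta\mathscr O(\lambda)\cong\mathscr O(\lambda)$. Hence $\beta\cong\mathrm{id}$. ∎

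## References

- [ABG] S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, *Quantum groups, the loop Grassmannian, and the Springer resolution*, J. Amer. Math. Soc. 17 (2004).
- [AJS] H. H. Andersen, J. C. Jantzen, W. Soergel, *Representations of quantum groups at a p-th root of unity and of semisimple groups in characteristic p: independence of p*, Astérisque 220 (1994).
- [AR] P. Achar, L. Rider, *The affine Grassmannian and the Springer resolution in positive characteristic*, Compos. Math. 152 (2016); arXiv:1408.7050.
- [BBM] A. Beilinson, R. Bezrukavnikov, I. Mirković, *Tilting exercises*, Mosc. Math. J. 4 (2004).
- [BF] R. Bezrukavnikov, M. Finkelberg, *Equivariant Satake category and Kostant–Whittaker reduction*, Mosc. Math. J. 8 (2008).
- [BM] T. Braden, R. MacPherson, *From moment graphs to intersection cohomology*, Math. Ann. 321 (2001).
- [BR1] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. Éc. Norm. Supér. 45 (2012); arXiv:1101.3702.
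- [BR2] R. Bezrukavnikov, S. Riche, *On two modular geometric realizations of an affine Hecke algebra*, arXiv:2402.08281.
- [D] C. Dodd, *Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras*, arXiv:1108.4028.
- [F] P. Fiebig, *Sheaves on moment graphs and a generalization of Verma flags*, Adv. Math. 217 (2008).
- [FW] P. Fiebig, G. Williamson, *Parity sheaves, moment graphs and the p-smooth locus of Schubert varieties*, Ann. Inst. Fourier 64 (2014).
- [GKM] M. Goresky, R. Kottwitz, R. MacPherson, *Equivariant cohomology, Koszul duality, and the localization theorem*, Invent. Math. 131 (1998).
- [J] D. Juteau, *Modular representations of reductive groups and geometry of affine Grassmannians*, arXiv:0804.2041.
- [JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014).
- [K] B. Keller, *Deriving DG categories*, Ann. Sci. Éc. Norm. Supér. 27 (1994).
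- [L] I. Losev, *On modular Soergel bimodules, Harish-Chandra bimodules, and category O*, arXiv:2302.05782.
- [MR1] C. Mautner, S. Riche, *On the exotic t-structure in positive characteristic*, Int. Math. Res. Not. (2016); arXiv:1412.6818.
- [MR2] C. Mautner, S. Riche, *Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirković–Vilonen conjecture*, J. Eur. Math. Soc. 20 (2018); arXiv:1501.07369.
- [R] S. Riche, *Kostant section, universal centralizer, and a modular derived Satake equivalence*, Math. Z. 286 (2017); arXiv:1411.3112.
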